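\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\xc}{\operatorname{xc}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\rkp}{\operatorname{rank}_+}

\title{Tropical Polars and the Extension Complexity\\ of Three-Dimensional Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every three-dimensional polytope with $n$ vertices is a projection of a polytope with at most $n^{1/2+o(1)}$ facets. Equivalently, a nonnegative matrix of rank four with $n$ rows has nonnegative rank at most $n^{1/2+o(1)}$. The exponent $1/2$ is optimal, and nothing is assumed about the position of the vertices or the size of their coordinates. Up to the term $o(1)$, this settles the three-dimensional case of a conjecture of Kwan, Sauermann and Zhao. The proof first describes the polar of the vertex set at the level of orders of magnitude, where $n^{o(1)}$ generators suffice. It then lifts this tropical description to an exact one, at a cost $n^{1/2+o(1)}$.
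\end{abstract}

\section{Introduction}

\subsection{Motivation and context}
The \emph{extension complexity} $\xc(\Pi)$ of a polytope $\Pi$ is the least number of facets of a polytope that projects linearly onto $\Pi$. It measures the size of the smallest linear program describing $\Pi$. A basic question is how large it can be when $\Pi$ has $n$ vertices and a fixed dimension. Counting parameters gives examples of order $\sqrt n$ \cite{FRT,Padrol}. Kwan, Sauermann and Zhao \cite{KSZ} showed that $\sqrt n$ is the right order for random polytopes, and put forward, tentatively, the conjecture that $O(\sqrt n)$ holds for all polytopes of a fixed dimension. We know of no published sublinear bound for arbitrary polytopes of dimension three.

The construction of \cite{KSZ} lets distant parts of the polytope share inequalities. Sharing creates error terms, which must be dominated by the slacks. For well-distributed vertices, distances provide this domination. For an arbitrary polytope, the slacks may range over an unbounded number of scales, and domination becomes a question of tropical nature.

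A related idea appears in the work of Akian, Allamigeon, Gaubert and Sergeev \cite{AAGS}. They prove that, for closed semialgebraic subsets of the nonnegative orthant over Puiseux series, taking the polar commutes with the signed valuation. Their argument is that an inequality which holds strictly at the tropical level lifts to a true inequality. Thus a polar may be computed tropically first and lifted afterwards. Our proof has two analogous steps, and we count the generators that each one needs.

\subsection{Main results}
Our main result, Theorem~\ref{t:main}, shows that for every $\varepsilon>0$, a nonnegative matrix of rank at most four with $n$ rows has nonnegative rank $O_\varepsilon(n^{1/2+\varepsilon})$. It follows that
\[
\max\{\xc(\Pi)\mid \Pi \text{ is a $3$-polytope with $n$ vertices}\}=n^{1/2+o(1)}
\]
(Corollary~\ref{c:xc}). We do not obtain the bound $O(\sqrt n)$ itself.

The tropical step is Theorem~\ref{t:weights}. Given $N$ vectors of $\R^4_{\geq0}$, it provides $N^{o(1)}$ weight functions with the following property. Any linear form in the polar of these vectors is bounded below by a multiple of one of the weights, and this bound is tight, up to a constant factor, at any prescribed vector where the form does not vanish. The proof uses an elimination procedure that stops after at most nine pivots, however many scales are present.

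The lifting step is Theorem~\ref{t:lift}. It turns identities and tropical inequalities that hold block by block into nonnegative factorizations of size $n^{1/2+o(1)}$. Section~\ref{s:ext} combines the two steps. It also shows that the valuation of a nonnegative matrix of rank four over Puiseux series has Barvinok rank $n^{o(1)}$ (Corollary~\ref{c:barvinok}).

\subsection{Related work}
Yannakakis \cite{Yan} identified extension complexity with nonnegative rank. The lower bound of order $\sqrt n$ is due to Fiorini, Rothvo\ss{} and Tiwary \cite{FRT} for polygons and to Padrol \cite{Padrol} in higher dimension. For polygons, Shitov \cite{Shitov} proved the upper bound $147n^{2/3}$. Black, Hertrich, Kober and Loho \cite{BHKL} recently obtained the order $\sqrt n$ for their virtual extension complexity, a relaxation of $\xc$. Our theorem applies to polygons too, but our subject is dimension three.

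The closest earlier work is \cite{KSZ}. From it we take the use of a simple enclosing polytope for vertices far from a facet, and the sharing of rescaled generators between blocks. With \cite{AAGS} we share the theme of lifting tropical inequalities, but no theorem. We rely on the partition theorem of Matou\v sek \cite{Mat} and the nets of Haussler and Welzl \cite{HW}. Several other devices are classical. Splitting the address of a table in two halves goes back to Lupanov \cite{Lup}. Pivoting on sampled violators is in the spirit of Clarkson \cite{Cla}. The proof of Theorem~\ref{t:lift} uses conformal decompositions, as in Rockafellar \cite{Roc}, and the recursion of range trees \cite{Ben}. We also use standard hashing by primes and by polynomials.

\section{Basic definitions}

\subsection{Nonnegative rank}
The \emph{nonnegative rank} $\rkp A$ of a nonnegative matrix $A$ is the least number of nonnegative vectors generating a cone that contains all the columns of $A$. It is invariant under transposition, subadditive, and submultiplicative for the entrywise product. For matrices of a given size, the condition $\rkp A\leq R$ is closed, as one sees by normalizing the generators.

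A \emph{slack matrix} of a polytope $\Pi$ lists the values of its facet inequalities at its vertices. It has rank $\dim\Pi+1$, and its nonnegative rank is $\xc(\Pi)$ \cite{Yan}.

\subsection{Simplicial partitions}
A \emph{simplex} will mean a cone generated by four nonzero vectors of $\R^4_{\geq0}$, called its \emph{vertices}. These may be dependent, or even equal. A linear form \emph{cuts} a simplex if it is negative at some vertex. A \emph{family} is a finite list of nonzero vectors of $\R^4_{\geq0}$, with repetitions allowed. We set $[K]=\{1,\dots,K\}$.

We recall the partition theorem for shallow planes \cite[Theorem 3.1]{Mat}. Let $1\leq k<m$. Any set of $m$ points of $\R^3$ can be partitioned into classes of $k$ to $2k$ points, each enclosed in a relatively open and possibly unbounded affine simplex, with the following property. A plane having at most $k$ of the points in one of its open sides crosses $O(\log(2m/k))$ of these simplices.

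\begin{lemma}\label{l:partition}
There is an integer $C_0$ such that the following holds for all integers $K\geq2$ and $k\geq1$. A family of at most $Kk$ vectors of a simplex $\Delta$ can be partitioned into at most $C_0K$ classes of at most $k$ members, each enclosed in a simplex included in $\Delta$, so that a linear form negative at no more than $k$ members cuts at most $C_0\log K$ of these simplices.
\end{lemma}
\begin{proof}
We work in the affine space $x_1+\dots+x_4=1$, and may assume that there are more than $2k$ members. If the points are distinct, apply the partition theorem. A form as in the statement takes a negative value on an enclosing simplex only if its zero plane crosses that simplex, or if it is negative on the whole class. The latter happens for at most one class. Now intersect the closed simplices with $\Delta$, triangulate, and halve the classes. This changes all counts by a bounded factor.

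If there are repetitions, perturb the points and do the same inside a fixed large tetrahedron. Pass to the limit along a subsequence on which the partition is constant, then intersect with $\Delta$ and triangulate. The bound for a form $w$ follows from the perturbed bound for $w+\gamma$, with $\gamma>0$ small.
\end{proof}

The sets $\{x\mid |w(x)|<|X(x)|\}$, where $w$ and $X$ are linear forms, have bounded VC-dimension. Hence, by \cite{HW}, every family $P$ has a \emph{$1/K$-net}: a subfamily of size $O(K\log K)$ that meets each such set containing at least $|P|/K$ members.

\begin{lemma}\label{l:avoid}
Let $N,q\geq2$. A set with at most $N$ elements has a collection of $(q\log N)^{O(1)}$ subsets such that, given an element $x$ and at most $q$ other elements, one of the subsets contains $x$ and avoids the others.
\end{lemma}
\begin{proof}
Number the elements and take the residue classes modulo the first $\lceil q\log_2N\rceil+1$ primes. One of these primes divides none of the $q$ differences.
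\end{proof}

\section{Polars and weights}\label{s:weights}

\subsection{Tropical lower bounds for linear forms}
\begin{definition}
Let $P$ be a family. A pair $(p,w)$ is \emph{admissible} if $p$ is a member of $P$ and $w$ is a linear form with $w(p)\neq0$ that is nonnegative at all the other members. A \emph{weight} is a function $\sigma:P\to\R_{\geq0}$. It \emph{selects} $(p,w)$ with factor $C$ if $\sigma(p)>0$ and
\begin{equation}\label{e:select}
\sigma(x)\,\frac{|w(p)|}{\sigma(p)}\leq C\,w(x)\qquad\text{for all members } x\neq p .
\end{equation}
\end{definition}
Over Puiseux series, the constant $C$ has valuation zero. Then \eqref{e:select} says that a tropical multiple of $\val\sigma$ lies below the vector $(\val w(x))_{x\in P}$ and touches it at $p$.

\begin{example}
Let $p_i=(1,t^i,t^{2i},0)$ with $t\geq2$, and let $w_j$ be the form such that $w_j(p_i)=(t^i-t^j)^2$. Consider weights supported on the indices $i\not\equiv j \pmod 2$. The constant weight selects $(p_{j-1},w_j)$ with factor $4$. It fails for $(p_{j+1},w_j)$ when $t$ is large, but this pair is selected with factor $4$ by the weight $t^{2i}$. So even neighbouring pairs may need very different weights.
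\end{example}

\begin{theorem}\label{t:weights}
For every $\beta>0$ there is a constant $C$ with the following property. Every family of at most $N$ vectors has a set of at most $CN^\beta$ weights such that each admissible pair is selected by one of them with factor $C$.
\end{theorem}

The proof rests on an elimination lemma, which we establish first.

\subsection{An elimination lemma}
Put $\kappa=5^{-11}$. Given $p\in\R^4$ and a form $w$ with $w(p)\neq0$, we say that a vector $x$ is \emph{bad} for a form $X$ if
\[
|w(x)X(p)|<\kappa\,|w(p)X(x)| .
\]
A \emph{position} consists of a basis of $\R^4$, a marked coordinate form $X$ of this basis, and a convex cone $D$. A \emph{move} with a vector $x$ replaces one basis vector by $x$, so as to obtain a new basis, and marks one of the new coordinates. It either leaves $D$ unchanged or intersects it with one of the cones
\begin{equation}\label{e:cone}
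\bigl\{y \bigm| \pm X_m(y)/X_m(x)\geq 4\,|X_j(y)/X_j(x)|\bigr\},
\end{equation}
where $X_j,X_m$ are old coordinates that do not vanish at $x$. The number of moves with a given $x$ is bounded, and their list does not depend on $(p,w)$.

\begin{lemma}\label{l:game}
Start from the standard basis and $D=\R^4$. An adversary repeatedly presents a vector of $D$ that is bad for the marked form $X$. We can choose the initial mark, and answer each vector by a move with it, so that $p\in D$ and $X(p)\neq0$ always hold, and the adversary can play at most nine times.
\end{lemma}
\begin{proof}
Normalize $w(p)=1$. Let $z_1,\dots,z_4$ be the current basis, $X_1,\dots,X_4$ its coordinates, and $T_j(y)=|w(z_j)X_j(y)|$. We maintain sets $J\subset I\subset[4]$ and a number $\gamma\geq\kappa$ such that $X_m(p)\neq0$ for $m\notin I$ and
\begin{equation}\label{e:inv}
T_j(p)\leq\gamma\quad(j\in I),\qquad T_j(y)\leq\gamma\|y\|\quad(j\in J,\ y\in D),
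\end{equation}
where $\|y\|=\max_{m\notin I}|X_m(y)/X_m(p)|$. Initially $I=\{j\mid X_j(p)=0\}$, $J=\emptyset$ and $\gamma=\kappa$. Since $\sum_jT_j(p)\geq1$, we have $I\neq[4]$ as long as $\gamma<1/4$. We always mark a coordinate with index outside $I$.

Let $x\in D$ be bad, so that $|w(x)|<\gamma\|x\|$. Rescaling vectors affects none of the notions above. We may thus assume that $X_k(p)=1$ for $k\notin I$ and that $\|x\|=1$. Choose $m\notin I$ with $|X_m(x)|=1$. Primes will denote the data after the move.

\textbf{Case 1:} $T_j(x)\leq4\gamma$ for all $j\in I$. Replace $z_m$ by $x$. The new coordinates are $X_m'=X_m/X_m(x)$ and $X_k'=X_k-X_k(x)X'_m$ for $k\neq m$. Hence $T'_m(p)=|w(x)|\leq\gamma$, and $T_k'(p)\leq T_k(p)+T_k(x)\leq5\gamma$ for $k\in I$. Add to $I$ the index $m$ and all indices $k$ with $X'_k(p)=0$, and reset $J=\emptyset$.

\textbf{Case 2:} an index $j\in I$ maximizing $T_j(x)$ satisfies $T_j(x)>4\gamma$. Then $j\notin J$ by \eqref{e:inv}. Put $Y=X_j/X_j(x)$. Since $|Y(p)|=T_j(p)/T_j(x)<1/4$, one of the two cones \eqref{e:cone} contains $p$. Intersect $D$ with it, so that $|Y(y)|\leq\|y\|/4$ on $D'$. Replace $z_j$ by $x$, which gives $X_j'=Y$ and $X_k'=X_k-X_k(x)Y$ for $k\neq j$.

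For $k\notin I$ and $y\in D'$, we have $|X'_k(y)-X_k(y)|\leq\|y\|/4$. It follows that $3/4\leq X'_k(p)\leq5/4$ and that $\|y\|'\geq\frac35\|y\|$ on $D'$. Moreover, for $y\in D'$,
\[
T_j'(y)=|w(x)Y(y)|\leq\tfrac14\gamma\|y\|,\qquad
T_k'(y)\leq T_k(y)+T_k(x)|Y(y)|\leq\tfrac54\gamma\|y\|\quad(k\in J).
\]
For $k\in I\setminus\{j\}$, the choice of $j$ gives $T'_k(p)\leq T_k(p)+T_j(p)\leq2\gamma$. Add $j$ to $J$.

In both cases, \eqref{e:inv} holds with $\gamma'=5\gamma$, and $(|I|,|J|)$ increases lexicographically. There are only ten values with $|J|\leq|I|\leq3$. A tenth move would therefore give $I=[4]$ with $\gamma=5^{10}\kappa<1/4$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:weights}]
The statement holds for $\beta=1$, with the indicators of the members as weights. We assume it for some $\beta\leq1$, with constant $C_\beta$, and prove it for every exponent larger than $\beta-(\beta/2)^{10}$. Iterating then reaches all positive exponents.

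Fix an integer $L$, let $N$ be large, and put $K=\lceil N^{1/L}\rceil$. In this proof, implied constants may depend on $\beta$ and $L$.

\emph{Programs and trees.} A \emph{node of height $i$} consists of a subfamily with at most $K^i$ members, a simplex enclosing it, and a position whose cone $D$ contains this simplex. Its \emph{candidates} are the four vertices of the simplex and the members of a fixed $1/K$-net of the subfamily. The root has height $L$. It consists of $P$, the orthant, and an initial position. We use two operations on a node.
\begin{itemize}
\item A \emph{descent}, for $i\geq1$, applies Lemma~\ref{l:partition} with $k=K^{i-1}$. It produces at most $C_0K$ nodes of height $i-1$, with the same position.
\item A \emph{pivot} makes a move with a candidate. It intersects the simplex with the new cone $D$, triangulates the result, and distributes among the pieces the members that lie in $D$. It produces $O(1)$ nodes of height $i$.
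\end{itemize}
A \emph{program} prescribes the initial mark and at most nine pivots, each specified by a height, the number of a candidate, and a move. There are $O((K\log K)^9)$ programs. A program defines a tree: at each height we perform the prescribed pivots on all nodes, discarding those on which they are not defined, and then we descend. At any stage of height $h$, the nodes have disjoint subfamilies, and there are $O(K^{L-h})$ of them.

\emph{The program of a pair.} Let $(p,w)$ be admissible, and follow the node containing $p$. If it has positive height and a candidate that is bad for the marked form, pivot according to Lemma~\ref{l:game}. Otherwise descend, until height $0$ is reached. The candidates lie in $D$, so there are at most nine pivots.

Let $h_1\geq h_2\geq\cdots$ be their heights. Put $h_0=L$ and append a final term $0$. Take the first $t$ with $h_{t+1}\leq(\beta/2)h_t$, and write $h=h_t$ and $h'=h_{t+1}$. Then
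\begin{equation}\label{e:heights}
h\geq(\beta/2)^9L,\qquad h'\leq(\beta/2)h<h .
\end{equation}
From now on we use the tree of the program formed by the first $t$ pivots. Let $\mathcal N$ be the set of its nodes of height $h$, after these pivots. For $\mu\in\mathcal N$, denote the vertices by $e_{\mu,1},\dots,e_{\mu,4}$ and the marked form by $X_\mu$. Let $\nu\in\mathcal N$ contain $p$, and put $X=X_\nu$ and $\theta=|w(p)/X(p)|>0$. The next operation on $\nu$ was a descent, so no vertex of $\nu$ is bad:
\begin{equation}\label{e:vertices}
|w(e_{\nu,k})|\geq\kappa\theta\,|X(e_{\nu,k})|\qquad(k\in[4]).
\end{equation}

\emph{Members of $\nu$.} Call a member $x$ of $\nu$ \emph{low} if $w(x)<\kappa\theta|X(x)|$. A low member other than $p$ is bad. At each height $i$ with $h'<i\leq h$, the net of the node of $p$ contains no bad member. Hence this node has at most $K^{i-1}$ low members. The two forms $w\pm\kappa\theta X$ are negative only at low members, so by Lemma~\ref{l:partition} at most $2C_0\log K$ of its children contain one.

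At each of the heights $h',\dots,h-1$, use Lemma~\ref{l:avoid} to keep a set of nodes that contains the node of $p$ and avoids its siblings with low members. Number the members of every node of height $h'$, and keep only those with the same number as $p$. We obtain a subfamily $P'$ that contains $p$ and no other low member of $\nu$. It is chosen from $K^{h'}(\log N)^{O(1)}$ possibilities.

\emph{The other nodes.} The form $w$ is negative at one member at most, and the simplices of the tree are nested. By Lemma~\ref{l:partition}, $w$ cuts $(\log N)^{O(1)}$ of the simplices of $\mathcal N$. Lemma~\ref{l:avoid} provides a set $\mathcal N'\subset\mathcal N$, chosen from $(\log N)^{O(1)}$ possibilities, that contains $\nu$ and no other cut node.

For each member $x$ of each $\mu\in\mathcal N$, fix an expression $x=\sum_k\xi_k(x)e_{\mu,k}$ with $\xi_k(x)\geq0$, and an index $k(x)$ maximizing $\xi_k(x)|X_\mu(e_{\mu,k})|$. Put $k=k(p)$. Then $X(e_{\nu,k})\neq0$, so \eqref{e:vertices} shows that $(e_{\nu,k},w)$ is admissible for the family $(e_{\mu,k})_{\mu\in\mathcal N'}$. By assumption, it is selected with factor $C_\beta$ by a weight $\tau$, chosen from $O(K^{\beta(L-h)})$ possibilities. Define
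\[
\sigma(x)=\tau(\mu)\,\frac{|X_\mu(x)|}{|X_\mu(e_{\mu,k})|}
\]
if $x\in P'$ lies in a node $\mu\in\mathcal N'$ and satisfies $k(x)=k$ and $X_\mu(x)\neq0$. Set $\sigma(x)=0$ otherwise. Then $\sigma(p)>0$, and $\sigma(x)\leq4\xi_k(x)\tau(\mu)$.

Let $x\neq p$ have positive weight. If $x$ lies in $\nu$, it is not low, so $w(x)\geq\kappa\theta|X(x)|=\kappa\sigma(x)|w(p)|/\sigma(p)$. If $x$ lies in $\mu\neq\nu$, then $\mu$ is not cut, and \eqref{e:vertices} gives
\[
w(x)\geq\xi_k(x)w(e_{\mu,k})
\geq\frac{\xi_k(x)\tau(\mu)\,|w(e_{\nu,k})|}{C_\beta\,\tau(\nu)}
\geq\frac{\kappa}{4C_\beta}\,\sigma(x)\frac{|w(p)|}{\sigma(p)} .
\]
Thus $\sigma$ selects $(p,w)$ with factor $4C_\beta/\kappa$.

\emph{Counting.} The weight $\sigma$ is determined by the program, the numbers $h,h',k$, and the choices of $P'$, $\mathcal N'$ and $\tau$. By \eqref{e:heights}, $h'+\beta(L-h)\leq\beta L-(\beta/2)^{10}L$. So the number of weights is
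\[
O\bigl(K^{10+\beta L-(\beta/2)^{10}L}\bigr)=O\bigl(N^{\beta-(\beta/2)^{10}+10/L}\bigr).
\]
Since $L$ is arbitrary, the claim follows.
\end{proof}

\section{Lifting of tropical inequalities}\label{s:lift}

\subsection{Cheap inequalities between matrices}
Fix an even integer $L$ and an integer $K\geq2$, and put $M=K^{L/2}$. From now on, products of matrices are entrywise. The letter $C$ denotes constants depending only on $L$, and $c$ denotes absolute constants.

\begin{definition}
A nonnegative matrix is \emph{thin} if its nonnegative rank is at most $CK^c$, and \emph{cheap} if it is at most $CMK^c$. We write $A\preceq B$ if $B-A$ is nonnegative and cheap. For a thin matrix $B$, we write $A\lesssim B$ if $A\preceq CB$.
\end{definition}

These relations are transitive. We may add $CK^c$ of them, multiply one by a thin matrix, or prove one separately on $CK^c$ submatrices forming a partition. We may also pad with zeros, add columns together, and pass to limits. The operations that increase $c$ will be nested a number of times that is independent of $L$. Our inductions of length $L$ only add relations, and so they affect only $C$.

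In this section, every row carries a word $\nu\in[K]^L$ and every column carries a word $\nu'\in[K]^L$. Shorter words are padded with the letter $1$. An entry is \emph{matched} if $\nu=\nu'$. Let $H$ be the matrix of the Hamming distances between $\nu$ and $\nu'$. Both $H$ and $L-H$ are thin, since each is a sum of $L$ nonnegative matrices with at most $K$ distinct rows. Splitting the words into halves, $\nu=(a,b)$ and $\nu'=(a',b')$, we write accordingly $H=H_{\rm I}+H_{\rm II}$. We identify the set of half-words with $[M]$.

\begin{theorem}\label{t:lift}
Let $A=\sum_{k=1}^Ty_kz_k$ with $T\leq8$, where the $y_k$ are real functions of the row and the $z_k$ are real functions of the column. Put $\bar A=\sum_k|y_k||z_k|$.
\begin{enumerate}
\item[\rm(i)] If $A$ vanishes at the matched entries, then $\pm A\lesssim\bar AH$.
\item[\rm(ii)] Suppose that the $y_k$ and $z_k$ are nonnegative, that the words have length $i$, and that each word is carried by at most $K^{L-i}$ rows. If $A\geq1$ at the matched entries, then $1\lesssim A+H$.
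\end{enumerate}
\end{theorem}

In tropical terms, $\bar A$ is the modulus of a signed sum, and $H$ records that the row and the column belong to different blocks. The constants do not depend on the magnitudes of the entries. We first treat functions of the words alone.

\begin{lemma}\label{l:bounded}
\begin{enumerate}
\item[\rm(i)] For every $f:[K]^L\to[0,1]$, we have $f(\nu)-f(\nu')\preceq H$.
\item[\rm(ii)] If no entry is matched, then $1\preceq H$.
\item[\rm(iii)] If $\pi$ is a permutation of $[K]^L$, and $H^\pi$ is the matrix of the Hamming distances between $\pi(\nu)$ and $\pi(\nu')$, then $H^\pi\lesssim H$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i). The matrix $H-f(\nu)+f(\nu')$ is the sum of the nonnegative matrices
\[
H_{\rm I}-f(a,b)+f(a',b)\qquad\text{and}\qquad H_{\rm II}-f(a',b)+f(a',b').
\]
The first has at most $M$ distinct columns, and the second at most $M$ distinct rows.

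(ii). Apply (i) to the indicator of the set of words carried by rows.

(iii). Fix a position $i$ and a letter $s$. On the columns with $\pi(\nu')_i=s$, apply (i) to the indicator of $\{\nu\mid\pi(\nu)_i\neq s\}$. Then sum over $s$ and $i$.
\end{proof}

\begin{lemma}\label{l:ratio}
For every $f:[K]^L\to\R$, we have $\pm(f(\nu)-f(\nu'))\lesssim(|f(\nu)|+|f(\nu')|)H$.
\end{lemma}
\begin{proof}
By treating the positive and negative parts separately and passing to a limit, we may assume that $f>0$. By Lemma~\ref{l:bounded}(iii), we may also assume that $f(a,b)$ is nondecreasing in the lexicographic order of $[M]^2$. Put
\[
s(a,b)=\prod_{a''\leq a}\frac{f(a'',b)}{f(a'',1)},\qquad \rho=\frac{s(a,b)}{s(a',b)} .
\]
If $a>a'$, telescoping gives $\rho\leq f(a,b)/f(a',M)$. If $a<a'$, then $\rho\leq f(a',1)/f(a',b)\leq1$. If $a=a'$, then $\rho=1$.

Write $f=f(a,b)$, and let $t\in[f(a',1),f(a',M)]$. In all three cases, $\rho f(a',b)$ and $\rho t$ are at most $f+t$. Hence the quantities
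\[
G=\rho\,(f(a',b)+t),\qquad F=f-t-\rho\,(f(a',b)-t)
\]
satisfy $G\leq2(f+t)$ and $|F|\leq3(f+t)H_{\rm I}$, because $F=0$ when $a=a'$.

Now take $t=f(\nu')$. For fixed $a'$, the columns of $2(f+t)-G$ and of $3(f+t)H_{\rm I}\pm F$ are affine in $t$. They are therefore convex combinations of two nonnegative vectors. This shows that $G\preceq2(f+t)$ and $\pm F\preceq3(f+t)H_{\rm I}$.

Next, the matrices $GH_{\rm II}\pm\rho\,(f(a',b)-t)$ are nonnegative, since $t=f(a',b)$ when $b=b'$. They have rank at most one on the rows with a given $b$, so they are cheap. Consequently,
\[
\pm(f-t)\preceq3(f+t)H_{\rm I}+GH_{\rm II}\preceq3(f+t)H .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lift}(i)]
We may assume that $T\geq2$. Let $E_\nu\subset\R^T$ be the span of the vectors $y=(y_k)$ of the rows carrying $\nu$. The vectors $z=(z_k)$ of the columns carrying $\nu$ lie in $E_\nu^\perp$.

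The section of a subspace by a closed orthant is generated by its extreme rays, and these have distinct supports. So there is a list of at most $3^T$ vectors of $E_\nu$ such that every vector of $E_\nu$ is a nonnegative combination of listed vectors lying in its own orthant. The same holds for $E_\nu^\perp$. These decompositions involve no cancellation, so they decompose $A$ and $\bar A$ in the same way. It is thus enough to treat the case
\[
A=\sum_ky_k(\nu)z_k(\nu'),\qquad\text{where } y(\nu)\perp z(\nu)\text{ for every word }\nu .
\]
Pairs of orthogonal vectors with no zero coordinate are dense among all pairs of orthogonal vectors, since $T\geq2$. So we may assume that no coordinate vanishes.

Restrict to the rows for which a given index $m$ maximizes $|y_k(\nu)z_k(\nu)|$, and put $f_k=z_k/z_m$. By orthogonality,
\[
A=\sum_ky_k(\nu)z_m(\nu')\bigl(f_k(\nu')-f_k(\nu)\bigr).
\]
Splitting the rows and columns by signs and applying Lemma~\ref{l:ratio}, we obtain
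\[
\pm A\lesssim\Bigl(\bar A+\sum_k|y_k(\nu)f_k(\nu)|\,|z_m(\nu')|\Bigr)H\preceq(T+1)\bar AH .
\]
The last step uses $|y_k(\nu)f_k(\nu)|\leq|y_m(\nu)|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lift}(ii)]
For $T=0$, this is Lemma~\ref{l:bounded}(ii).

Let $T=1$. The same lemma disposes of the rows and columns that have no matched entry. On the others, let $f(\nu)>0$ be the minimum of $y_1$ over the rows carrying $\nu$. Then $z_1\geq1/f(\nu')$. Put $r=f(\nu)/f(\nu')$. The identity
\[
A-r=(y_1-f(\nu))z_1+f(\nu)\bigl(z_1-1/f(\nu')\bigr)
\]
shows that $r\preceq A$. Lemma~\ref{l:ratio} gives $1-r\lesssim(1+r)H\preceq H+Lr$, and the claim follows.

Let $T\geq2$, and argue by induction on $T$. Call an entry \emph{high} if $y_Tz_T\geq1/2$. At a matched entry that is not high, the first $T-1$ terms sum to at least $1/2$. So the induction hypothesis disposes of the columns with no high matched entry.

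Extend the words of the rows to distinct words of length $L$, so that the rows carrying a given word appear by nondecreasing $y_T$. Give each remaining column the extended word of the first row at which it has a high matched entry. Let $H_j$ be the Hamming distance on the first $j$ letters, so that $H_i=H$. The case $T=1$ gives $1\lesssim A+H_L$.

Let $i<j\leq L$. Consider the rows whose $j$th letter is $s$ and the columns whose $j$th letter is $s'\neq s$. The entries with $H_{j-1}=0$ are all high if $s>s'$, and none is high if $s<s'$. The case $T=1$ or the induction hypothesis, applied to the words of length $j-1$, gives $1\lesssim A+H_{j-1}$ on this submatrix. Putting these submatrices together, we get
\[
H_j-H_{j-1}\lesssim A+H_{j-1}.
\]
Hence $H_L\lesssim A+H_i$, which completes the proof.
\end{proof}

\subsection{Creating a margin}
The constants lost in Theorem~\ref{t:lift} will be absorbed by the following matrix.

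\begin{lemma}\label{l:dilute}
There is a thin matrix $Q$ that equals $1$ at the matched entries, depends only on the letterwise differences of $\nu$ and $\nu'$, and satisfies
\[
1-Q\preceq H,\qquad QH\preceq\delta H,\qquad\text{where }\delta=L/K^3 .
\]
\end{lemma}
\begin{proof}
Take a prime $\ell\in[K^3,2K^3]$, and regard half-words as polynomials of degree less than $L/2$ over $\mathbb F_\ell$. Let $e_{\rm I}$ be the proportion of the points of $\mathbb F_\ell$ at which $a$ and $a'$ agree. Define $e_{\rm II}$ likewise from $b$ and $b'$, and put $Q=e_{\rm I}e_{\rm II}$. The matrices $e_{\rm I}$, $e_{\rm II}$, $1-e_{\rm I}$ and $1-e_{\rm II}$ have nonnegative rank at most $\ell^2$, so they are thin.

We have $e_{\rm I}=1$ if $a=a'$, and $e_{\rm I}\leq\delta$ otherwise. Nonnegative matrices depending only on $(a,a')$ are cheap. Therefore $1-e_{\rm I}\preceq H_{\rm I}$ and $QH_{\rm I}\preceq e_{\rm I}H_{\rm I}\preceq\delta H_{\rm I}$. The same holds for the second halves. Finally, $1-Q\preceq(1-e_{\rm I})+(1-e_{\rm II})$.
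\end{proof}

\section{Extended formulations in dimension three}\label{s:ext}

\begin{theorem}\label{t:main}
For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that every nonnegative real matrix $S$ with $n$ rows and rank at most four satisfies $\rkp S\leq C_\varepsilon n^{1/2+\varepsilon}$.
\end{theorem}

\begin{corollary}\label{c:xc}
For $n\geq4$, the largest extension complexity of a three-dimensional polytope with $n$ vertices lies between $2\sqrt{3n-3}-2$ and $C_\varepsilon n^{1/2+\varepsilon}$. The upper bound also holds for polytopes with $n$ facets.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{t:main} to a slack matrix or to its transpose. The lower bound holds for generic simplicial polytopes, by \cite[Corollary 18]{Padrol}.
\end{proof}

To prove Theorem~\ref{t:main}, we build local models of the columns of $S$, add them up, and absorb the error.

\subsection{Local models of the columns}
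Delete the zero rows, and write the entries of $S$ as $w(u)$, where the rows $u$ are vectors of $\R^4$ and the columns $w$ are linear forms. The sum of the columns is positive on all rows. So we can choose coordinates in which the rows form a family $U\subset\R^4_{\geq0}$.

Fix an even integer $L$, and assume that $n$ is large in terms of $L$. Put $K_0=\lceil n^{1/L}\rceil$ and $K=C_0K_0$, so that $M=K^{L/2}\leq C\sqrt n$. Apply Lemma~\ref{l:partition} recursively with parameter $K_0$, starting from the orthant. We obtain a tree of depth $L$ with nested simplices, whose leaves are single rows. Replace the simplex of each leaf by the ray of its row.

A node $g$ of depth $j$ is named by a word of $[K]^j$ and contains at most $K^{L-j}$ rows. Each row receives the word of its leaf. Denote the vertices of the simplex of $g$ by $p_{g,1},\dots,p_{g,4}$, and write each row $u\in g$ as $\sum_k\xi_{g,k}(u)p_{g,k}$ with $\xi_{g,k}(u)\geq0$.

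Every column $w$ is nonnegative on $U$. Hence it cuts no leaf, and it cuts at most $(C_0\log K_0)^L$ nodes of each depth. The parent of a cut node is cut. We call a pair $x=(g,w)$ \emph{active} if $g$ is the root or a child of a node cut by $w$. An active pair is \emph{cut} if $w$ cuts $g$, and \emph{terminal} otherwise. Each column has at most $K^2$ active pairs, and its terminal nodes partition $U$.

\begin{proposition}\label{p:models}
We can attach to each active pair $x=(g,w)$ a vector $B_x=\sum_{k=1}^4t_{x,k}\in\R^U$, and divide the active pairs into at most $K^6$ types, so that the following holds.
\begin{enumerate}
\item[\rm(i)] On each type, $t_{x,k}(u)$ is the product of a nonnegative function of $u$ and a function of $x$. The latter is nonnegative at terminal pairs.
\item[\rm(ii)] $B_x(u)=w(u)$ for $u\in g$.
\item[\rm(iii)] If $g$ has depth $j\geq1$, then $t_{x,k}$ vanishes on the rows whose $j$th letter differs from that of $g$.
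\item[\rm(iv)] $|t_{x,k}(u)|\leq Cw(u)$ for $u\notin g$, and $t_{x,k}$ vanishes on every node that is cut by $w$ and disjoint from $g$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $g$ have depth $j$. At each depth $i\leq j$, Lemma~\ref{l:avoid} gives a set of nodes that contains the ancestor of $g$ and no other cut node; here a node counts as its own ancestor. Let $\mathcal G$ consist of the nodes of depth $j$ that have all their ancestors in these sets and the same last letter as $g$. There are $K(\log n)^{C}$ possibilities for $\mathcal G$, and no node of $\mathcal G\setminus\{g\}$ is cut by $w$.

For each $k$, apply Theorem~\ref{t:weights} with $\beta=1/L$ to the family $(p_{g',k})_{g'\in\mathcal G}$. If $w(p_{g,k})\neq0$, the pair $(p_{g,k},w)$ is admissible, and it is selected by a weight $\sigma_k$ chosen from $CK$ possibilities. If $w(p_{g,k})=0$, take $\sigma_k=1$. Define
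\[
t_{x,k}(u)=\xi_{g',k}(u)\,\sigma_k(g')\cdot\frac{w(p_{g,k})}{\sigma_k(g)}\qquad\text{for }u\in g'\in\mathcal G,
\]
and $t_{x,k}(u)=0$ on the other rows. The type of $x$ is $(j,\mathcal G,\sigma_1,\dots,\sigma_4)$.

Properties (i)--(iii) and the second part of (iv) hold by construction. For $u\in g'\in\mathcal G\setminus\{g\}$, inequality \eqref{e:select} gives
\[
|t_{x,k}(u)|\leq C\,\xi_{g',k}(u)\,w(p_{g',k})\leq Cw(u),
\]
since $g'$ is not cut.
\end{proof}

\subsection{Summing the local models}
For an active pair $x=(g,w)$ of depth $j$, let $H_x(u)$ and $Q_x(u)$ be the entries of $H$ and $Q$ for two words: the first $j$ letters of $u$, and the word of $g$. Put
\[
\bar B_x=\sum_k|t_{x,k}|,\qquad R_w=\sum_{x=(g,w)\text{ terminal}}Q_xB_x .
\]
A relation between indexed vectors will mean the corresponding relation between the matrices having these vectors as columns. By Proposition~\ref{p:models}(i), the matrices with columns $\bar B_x$ and $R_w$ are thin.

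For a cut pair $x=(g,w)$ of depth $j-1$ and a letter $s$, we write $xs$ for the pair formed by the child $gs$ and $w$. If this child does not exist, we set $B_{xs}=\bar B_{xs}=0$. Let $1_s$ be the indicator of the rows whose $j$th letter is $s$. On these rows, $H_{xs}=H_x$ and $Q_{xs}=Q_x$. Moreover, $B_{xs}$ and $\bar B_{xs}$ vanish on all other rows, by Proposition~\ref{p:models}(iii).

\begin{lemma}\label{l:telescope}
We have $R_w-S(\cdot,w)\preceq C\delta\sum_x\bar B_xH_x$, where the sum runs over the active pairs of $w$.
\end{lemma}
\begin{proof}
At the root, $Q_xB_x=S(\cdot,w)$. Telescoping along the tree gives
\[
R_w-S(\cdot,w)=\sum_{x\text{ cut}}\ \sum_{s\in[K]}Q_x\,(B_{xs}-1_sB_x).
\]
Fix $s$ and the types of $x=(g,w)$ and of $xs$. Then $B_{xs}-1_sB_x$ is a sum of at most eight products of a row function and a column function. By Proposition~\ref{p:models}(ii), it vanishes on the rows of $g$, that is, where $H_x=0$. Theorem~\ref{t:lift}(i) gives
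\[
B_{xs}-1_sB_x\lesssim(\bar B_{xs}+1_s\bar B_x)H_x .
\]
Multiply by $Q_x$, use $Q_xH_x\preceq\delta H_x$, and sum over $s$ and $x$.
\end{proof}

\begin{lemma}\label{l:absorb}
For the active pairs $x=(g,w)$, we have $\bar B_xH_x\lesssim R_w$.
\end{lemma}
\begin{proof}
Fix the type of $x$ and an index $k$, and put $t=|t_{x,k}|$. Let $x_0,\dots,x_j=x$ be the active pairs on the path from the root to $g$. Let $1\leq i\leq j$, let $s$ be a letter different from the $i$th letter of $g$, and put $z=x_{i-1}s$. Define $B'_z=B_z$ if $z$ is terminal, and $B'_z=0$ otherwise. In this proof, $1_s$ refers to the $i$th letter.

The rows with $1_s=1$ and $H_{x_{i-1}}=0$ are those of the node of $z$, which is disjoint from $g$. On them, Proposition~\ref{p:models}(ii) and (iv) give $t\leq CB_z'$.

Fix $s$ and the type of $z$. Restrict to the rows with $1_s=1$ on which the row factor of $t$ is positive, and to the columns on which its column factor is positive. Apply Theorem~\ref{t:lift}(ii) to $CB'_z/t$, with the words of length $i-1$. Multiplying back by $t$, we obtain
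\[
1_st\lesssim B'_z+1_stH_{x_{i-1}} .
\]
This relation is trivial on the rows and columns that were left out.

Now multiply it by $Q_{x_{i-1}}$, and add the relation $(1-Q_{x_{i-1}})1_st\preceq1_stH_{x_{i-1}}$ given by Lemma~\ref{l:dilute}. Since $QH\preceq\delta H\preceq H$, we get
\[
1_st\lesssim Q_zB'_z+1_stH_{x_{i-1}} .
\]
Distinct letters $s$ give distinct nodes. So summing over $s$ yields
\[
t\,(H_{x_i}-H_{x_{i-1}})\lesssim R_w+tH_{x_{i-1}} .
\]
As $H_{x_0}=0$, induction on $i$ gives $tH_x\lesssim R_w$. It remains to sum over $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Each column has at most $K^2$ active pairs. Lemmas~\ref{l:telescope} and~\ref{l:absorb} therefore give
\[
(1-C\delta K^2)R_w\preceq S(\cdot,w).
\]
Here $\delta K^2=L/K$, so $C\delta K^2\leq1$ when $n$ is large in terms of $L$. Then $S$ is the sum of a thin matrix and a cheap matrix, whence
\[
\rkp S\leq CMK^c\leq Cn^{1/2+c/L}.
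\]
The constant $c$ is absolute, so we may choose $L\geq c/\varepsilon$. Small values of $n$ are covered by the bound $\rkp S\leq n$.
\end{proof}

\subsection{Valuation of slack matrices}
Let $\K$ be the real closed field of generalized Puiseux series, with the valuation $\val$ used in \cite{AAGS}. The \emph{Barvinok rank} of a matrix over $\R\cup\{-\infty\}$ is the least number of matrices of the form $(a_i+b_j)$ of which it is the entrywise maximum \cite{DSS}. The next result shows that the factor $\sqrt n$ is entirely due to the lifting step.

\begin{corollary}\label{c:barvinok}
If $\mathbf S$ is a nonnegative matrix over $\K$ with $n$ rows and rank at most four, then $\val\mathbf S$ has Barvinok rank $O_\varepsilon(n^{\varepsilon})$ for every $\varepsilon>0$.
\end{corollary}
\begin{proof}
First let $S$ be real. For each type and each $k$, let the column $w$ of a new matrix be the entrywise maximum of the vectors $t_{x,k}$ over the terminal pairs $x=(g,w)$ of this type, or zero if there is none. By Proposition~\ref{p:models}, we obtain at most $4K^6\leq Cn^{6/L}$ nonnegative matrices $T_i$ of rank at most one, such that $T_i\leq CS$ and $S\leq4\max_iT_i$.

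For matrices of a fixed size, this is a first-order statement. By Tarski's principle, it holds over $\K$. Taking valuations gives $\val\mathbf S=\max_i\val\mathbf T_i$.
\end{proof}

\section{Concluding remarks}
We have determined the exponent of the worst-case extension complexity of three-dimensional polytopes. The proof separates a tropical problem, solved with $n^{o(1)}$ generators, from a lifting problem, whose cost matches the lower bound given by counting parameters. Two questions remain.

The first is whether the factor $n^{o(1)}$ can be removed, as the conjecture of \cite{KSZ} predicts. We lose it both in Theorem~\ref{t:weights} and in the branching of the tree, and our constants $C_\varepsilon$ grow very quickly as $\varepsilon\to0$.

The second concerns higher dimensions. Lemma~\ref{l:game} and Theorem~\ref{t:lift} extend to any fixed number of coordinates, with other constants. Dimension three is needed only for the logarithmic bound of Lemma~\ref{l:partition}. From dimension four on, this bound becomes a power of $K$, and our argument as it stands gives no nontrivial estimate.

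\end{document}
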